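\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\vm}{\mathbf{m}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Ram}{Ram}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Cl}{Cl_{num}}
\DeclareMathOperator{\ddiv}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

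\begin{document}

\title[Boundaries for singularities with an endomorphism]{On log canonical boundaries for singularities with a noninvertible finite endomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a normal isolated singularity $(X,0)$ with a finite endomorphism of degree at least $2$ carries a boundary $\Delta$ such that $(X,\Delta)$ is log canonical. Nothing is assumed about $K_X$ or the ramification. The same holds for every normal singularity with a contracting algebraic finite endomorphism.
\end{abstract}

\maketitle

\section{Introduction}

Consider an affine toric variety $X$. Squaring on the torus extends to a finite endomorphism of $X$. In general $X$ is not $\QQ$-Gorenstein, but the reduced branch divisor $\Delta$ of this map is the toric boundary, and $(X,\Delta)$ is log canonical (lc). We show that such a boundary exists far beyond the toric case.

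We work over $\CC$. A singularity $(X,0)$ is a normal variety with a closed point. It is \textbf{of lc type} if near $0$ there is an effective $\QQ$-divisor $\Delta$ such that $K_X+\Delta$ is $\QQ$-Cartier and $(X,\Delta)$ is lc. A \textbf{finite endomorphism} $\phi$ of $(X,0)$ is a finite $\CC$-endomorphism of $\Spec R$, where $(R,\mm)$ is the henselization or the completion of $\OO_{X,0}$. We call $\phi$ \textbf{algebraic} in the first case and \textbf{formal} in the second. Finite self-maps of varieties fixing $0$ give algebraic endomorphisms, and finite holomorphic germs give formal ones. We say $\phi$ is \textbf{contracting} if $(\phi^k)^*\mm\subseteq\mm^2$ for some $k$.

\begin{thm}\label{isolated}
An isolated singularity with an algebraic or formal finite endomorphism of degree $\geq2$ is of lc type.
\end{thm}

\begin{thm}\label{contracting}
Any singularity with a contracting algebraic finite endomorphism is of lc type.
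\end{thm}

The conclusion cannot be improved to $\QQ$-Gorenstein or to klt type, as a cone over the product of $\mathbb{P}^1$ and an elliptic curve shows \cite[Example 1.5]{Z15}. Nor can ``contracting'' be replaced by ``noninvertible'', since $V\times\mathbb{A}^1$ has the endomorphism $(y,t)\mapsto(y,t^2)$ for every $V$.

Let us recall what was known. Surfaces are treated in \cite{Wah,Fav}. Boucksom, de Fernex and Favre \cite{BdFF} proved that a $\QQ$-Gorenstein isolated singularity with a noninvertible finite endomorphism is lc, and Broustet and H\"oring \cite{BH} studied the nonisolated $\QQ$-Gorenstein case. Y.~Zhang \cite[Theorem 1.1]{Z15} proved that an isolated singularity is $\QQ$-Gorenstein and lc if it has such an endomorphism that is \'etale in codimension one. He asked whether the ramified case is of lc type \cite[Question 1.6]{Z15}; see also \cite[Question 1.1]{BG}. Theorem \ref{isolated} answers this question.

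Without hypotheses on $K_X$ or the ramification, log discrepancies defined by limits were known to be nonnegative \cite{BdFF,Y22}. That property does not yield a boundary, by an example in \cite{Z14}. On the projective side, Yoshikawa \cite{Y26} recently constructed log Calabi--Yau boundaries from int-amplified endomorphisms of varieties that are $\QQ$-Gorenstein or of klt type.

Both theorems above are cases of the following one, whose last part contains Zhang's theorem. Put
$$\mm_k=(\phi^k)^*\mm\cdot R,\qquad \fs=\bigcap_k\overline{\mm_k},$$
where the bar denotes integral closure. Let $\Ram(\phi)$ be the ramification divisor.

\begin{thm}\label{main}
Let $\phi$ be a finite endomorphism of $(X,0)$, where $\phi$ is algebraic or the singularity is isolated. Suppose that $\Spec R$ is $\QQ$-Gorenstein and lc at some point of $V(\fs)$, closed or not. Then:
\begin{enumerate}
\item $(X,0)$ is of lc type.
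\item If $\phi$ is algebraic, then $\Spec R$ has an lc boundary supported on $\bigcup_{k=1}^N\phi^k(\Ram(\phi))$ for some $N$.
\item If $\phi$ is \'etale in codimension one, then $X$ is $\QQ$-Gorenstein and lc at $0$.
\end{enumerate}
The hypothesis on $V(\fs)$ holds if $\phi$ is contracting. It also holds if $\deg\phi\geq2$ and $X\setminus\{0\}$ is $\QQ$-Gorenstein and lc.
\end{thm}

We first show that the infinite sum $\sum_{k\geq1}(\deg\phi)^{-k}\phi^k_*\Ram(\phi)$ behaves numerically like an lc boundary. We then make it finite by a truncation theorem that involves no dynamics. Here is its simplest case.

\begin{thm}[see Theorem \ref{trunc}]
Let $Y$ be a normal $\QQ$-Gorenstein projective variety, and let $\Theta_1,\Theta_2,\dots$ be effective $\RR$-Cartier divisors of finite total degree. If $(Y,\sum_{k\leq N}\Theta_k)$ is lc for all $N$, then $(Y,\sum c_k\Theta_k)$ is lc for some finite nonnegative combination with numerical class $\sum_k[\Theta_k]$.
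\end{thm}

The closest earlier work is \cite{Y26}. In the projective $\QQ$-Cartier setting it contains the series above, its log canonicity via norms, the idea of correcting finitely many coefficients, and the use of Xu's theorem \cite{Xu} on the non-klt locus. Its induction, like that of \cite{LM}, needs invariant divisorial valuations. We instead do adjunction along arbitrary quasi-monomial valuations. For this we borrow from \cite{LX,BLX} the method of combining Diophantine approximation with the ACC for lc thresholds.

We do not settle the following stronger form of Theorem \ref{main} for nonisolated singularities.

\begin{que}
Let $\phi$ be a formal finite endomorphism. If $\Spec R$ is of lc type at some point of $V(\fs)$, is $(X,0)$ of lc type?
\end{que}

\section{Preliminaries}

\subsection{Varieties over a henselian base}

Let $S=\Spec\OO^h_{X,0}$. An \textbf{$S$-variety} is an integral scheme projective over $S$, not necessarily dominant. Finitely many $S$-varieties, maps and divisors are defined over a common \'etale neighborhood of $0$, and numerical triviality on fibers is an open condition. So resolution of singularities, \cite{BCHM} and the results quoted below apply to them.

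Let $N^1(W)$ be the space of $\RR$-Cartier divisors on $W$ modulo numerical equivalence over $S$, with a fixed norm. We write $A_{W,D}$ for log discrepancy, and say that $(W,D)$ is \textbf{sub-lc} if $A_{W,D}\geq0$, allowing negative coefficients.

A klt pair $(Y,\Delta)$ over $S$ has a small $\QQ$-factorialization. Indeed, take one over an \'etale neighborhood on which divisors spanning $N^1$ of a resolution are defined. It stays $\QQ$-factorial over $S$, because numerically trivial $\QQ$-divisors on the resolution descend to $Y$ \cite[Theorem 5.11]{BdFFU}.

Suppose $W$ is smooth of dimension $n\geq2$ and its reduced closed fiber is an snc divisor $\sum G_i$. Fix a very ample $H$ and put $\deg L=\sum_iL\cdot H^{n-2}\cdot G_i$. If $L\geq0$ contains no $G_i$, restriction to the $G_i$ gives
\begin{equation}\label{degree}
\|[L]\|\leq C\deg L,\qquad \mult_pL\leq\deg L\quad(p\in W),
\end{equation}
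with $C$ independent of $L$. If $W$ lies over the closed point, the same holds for all $L\geq0$ with the usual degree.

\subsection{Results from birational geometry}

\begin{thm}\label{known}\
\begin{enumerate}
\item \cite[Theorem 3.1, Lemma 2.3]{Z15} Every normal $V$ has a projective birational $\QQ$-factorial klt model $Y$ such that $K_Y+E$ lies in the closed movable cone over $V$, where $E$ is the reduced exceptional divisor. An exceptional $\RR$-divisor in this cone is $\leq0$.
\item \cite[Theorem 1.1]{HMX} There is $\epsilon_0>0$, depending only on $\dim Y$, with the following property. If $Y$ is klt, $F$ is reduced and $\QQ$-Cartier, and $(Y,(1-\epsilon_0)F)$ is lc, then $(Y,F)$ is lc.
\item \cite[Corollary 1.6]{HX} If $Y\to V$ is projective, $(Y,\Delta)$ is lc with $\Delta\geq0$ rational, and $K_Y+\Delta\equiv_V0$, then $K_Y+\Delta\sim_{\QQ,V}0$.
\item \cite[Theorem 6.1]{Fuj} Let $p:W\to Y$ be proper, $W$ smooth, and $B$ an snc $\RR$-divisor with coefficients in $[0,1]$. If $L\sim_{\RR,p}K_W+B$ is Cartier and $G\geq0$ is an integral divisor supported on $B$, then $R^1p_*\OO(L)\to R^1p_*\OO(L+G)$ is injective.
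\item \cite[Theorem 1.1]{Xu} Let $\eta$ be a point of a klt $Y$, and $\fa_\bullet$ a graded sequence of $\mm_\eta$-primary ideals with finite lc threshold. Then some quasi-monomial valuation $v$ centered at $\eta$ has $v(\fa_\bullet)=1$ and $A_Y(v)=\lct(\fa_\bullet)$.
\end{enumerate}
\end{thm}

In (5), $\eta$ may be any point of an $S$-variety. Its strict henselization is that of a closed point on a klt variety over an algebraically closed field. Primary ideals descend to that variety, and the valuation obtained there induces the required one on $Y$.

\subsection{Pullback of Weil divisors}\label{weil}

Let $T=\Spec R$, with $R$ as in the introduction and $\dim R\geq2$. Let $\pi:W\to T$ be the base change of a log resolution of $X$ and the ideal of $0$, with exceptional prime divisors $E_i$. The estimates \eqref{degree} hold also when $R$ is complete. Valuations in this subsection are divisorial and have a center on $T$. Fix one, $v_0$, centered at $\mm$.

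Izumi's theorem \cite{Rees} gives, for each $v$, a constant with
\begin{equation}\label{izumi}
v(f)\leq C_v\ord_\mm(f)\qquad(f\in R).
\end{equation}
If $v=\ord_E$ is not centered at $\mm$, first bound it by the order at a closed point of $E$ on a regular model.

For a $\QQ$-Weil divisor $D$ we set, following \cite{dFH,BdFF},
$$v(D)=\inf_m\tfrac1m v(\OO_T(-mD)),\qquad \pi^*D=\sum_{F\subset W}\ord_F(D)F,$$
where $m$ is sufficiently divisible. The function $D\mapsto v(D)$ is monotone, subadditive and positively homogeneous. Put
$$\delta_D(v)=v(D)+v(-D)=\inf_m\tfrac1m v\bigl(\OO_T(mD)\cdot\OO_T(-mD)\bigr).$$
Let $[D]$ be the class of the strict transform of $D$ in the finite dimensional space $\Cl(T)=N^1(W)_\QQ/\langle E_i\rangle$. The next lemma is essentially in \cite{BdFF,BdFFU}.

\begin{lem}\label{pullback}\
\begin{enumerate}
\item If $D=\pi_*L$ with $L\equiv0$, then $v(D+D')=v(L)+v(D')$ for all $D'$. In particular, $\delta_{D'}$ depends only on $[D']$.
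\item There is a constant $C$ with $\|[D]\|\leq C\delta_D(v_0)$ for all $D$.
\item For a finite endomorphism $\phi$, we have $w(\phi^*D)=(\phi_*w)(D)$, where $(\phi_*w)(f)=w(\phi^*f)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For $f\in\OO_T(-mD)$, the negativity lemma gives $\ddiv_Wf\geq mL$. So $v(D)\geq v(L)$. Choose an ample $H\leq0$ on $W$. Since $H-mL$ is ample, $v(D)\leq v(L)-v(H)/m$ for all $m$. Hence $v(\pm D)=\pm v(L)$, and subadditivity gives the claim.

(2) Let $f\in\OO_T(mD)$ and $f'\in\OO_T(-mD)$. The strict transform $L$ of $\ddiv f+mD$ is effective. It is at most the strict transform of $\ddiv(ff')$, whose class is $-\sum\ord_{E_i}(ff')E_i$. By \eqref{degree} and \eqref{izumi}, $m\|[D]\|\leq C'\deg L\leq Cv_0(ff')$.

(3) The inequality $\leq$ is clear. If $f\in\OO_T(-m\phi^*D)$, the $i$-th coefficient $\sigma_i$ of its characteristic polynomial lies in $\OO_T(-imD)$. Thus $w(f)\geq\min_i(\phi_*w)(\sigma_i)/i\geq m(\phi_*w)(D)$.
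\end{proof}

\subsection{Residues along quasi-monomial valuations}\label{residues}

Let $v$ be a nontrivial quasi-monomial valuation over an $S$-variety. On a sufficiently high smooth model $W$ there are an snc divisor $\Sigma_1+\dots+\Sigma_r$ and a component $Z$ of $\bigcap\Sigma_j$ such that $v=v_\alpha$ is monomial along $Z$, with $\QQ$-linearly independent weights $\alpha\in\RR^r_{>0}$ \cite[Section 3]{JM}. We call $W$ \textbf{adapted} to $v$. The residue field of $v$ is $\CC(Z)$.

Let $x_j$ be local equations of the $\Sigma_j$. A local equation of an effective Cartier divisor $D$ has a unique term $g_\vm x^\vm$ of lowest weight, with $0\neq g_\vm\in\OO_Z$. Put $\vm(D)=\vm$ and $D_Z=\ddiv(g_\vm)\geq0$, and extend both $\RR$-linearly. Then
$$v(D)=\langle\vm(D),\alpha\rangle,\qquad D_Z\sim_\RR\Bigl(D-\sum\vm(D)_j\Sigma_j\Bigr)\Big|_Z.$$
We call $D$ \textbf{balanced} if $\vm(D)=(1,\dots,1)$. A $\QQ$-divisor is balanced exactly when $A_{W,D}(v)=0$. A balanced $\RR$-divisor is a convex combination of nearby balanced $\QQ$-divisors with the same support.

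Let $D$ be rational and balanced, and let $\omega$ be a local generator of $\OO(l(K_W+D))$. Choose $v$-units $y_i$ whose residues form a transcendence basis of $\CC(Z)$, and write
$$\omega=f\,(d\log x_1\wedge\dots\wedge d\log x_r\wedge dy_1\wedge\dots\wedge dy_e)^{\otimes l}.$$
Then $v(f)=0$, and the form $\Res_v\omega=\bar f\,(d\bar y_1\wedge\dots\wedge d\bar y_e)^{\otimes l}$ has divisor $-lD_Z$ where $\omega$ is a generator. Changing the $y_i$, or replacing the $x_j$ by any functions with independent values, multiplies $\Res_v\omega$ by a nonzero constant. This is because $x_j\partial/\partial x_j$ sends $v$-units to elements of positive value. Hence residues commute, up to constants, with algebraic extensions of valued fields. It also follows that $A_{Z,D_Z}$ is unchanged by crepant pullback to a higher adapted model, for every balanced $\RR$-divisor $D$.

We need a variant of inversion of adjunction \cite{Kaw}.

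\begin{lem}\label{inversion}
Let $\Delta\geq0$ be an $\RR$-divisor on a normal $S$-variety $Y$ with $K_Y+\Delta$ $\RR$-Cartier. Let $p:W\to Y$ be adapted to $v$, and write $K_W+D=p^*(K_Y+\Delta)$. If $D$ is balanced and $(Z,D_Z)$ is sub-lc, then $(Y,\Delta)$ is lc near $p(Z)$.
\end{lem}

\begin{proof}
We may assume that $p$ is a log resolution. Then no component of $D$ with coefficient $>1$ meets $Z$. After blowing up $Z$, we have a component $F$ of $D$ with coefficient $1$, with image $p(Z)$, and disjoint from all components with coefficient $>1$.

Let $\Sigma$ be the reduced union of the support of $D$ and the exceptional divisors. Put $L=\Sigma-\lceil D\rceil=L^+-L^-$. Then $L^+$ is exceptional, and $L^-$ is supported exactly on the components with coefficient $>1$. The divisor $B=D+L-F$ has coefficients in $(0,1]$ along all of $\Sigma-F$, and $L-F\sim_{\RR,p}K_W+B$. By Theorem \ref{known}(4),
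$$R^1p_*\OO(L-F)\to R^1p_*\OO(L^+-F)$$
is injective. The section $1$ of $\OO_F(L)=\OO_F(L^+)$ lifts to $\OO(L^+)$. So, locally on $Y$, it lifts to some $g\in p_*\OO(L)\subseteq\OO_Y$. This function equals $1$ on $p(F)$ and vanishes on $p(L^-)$, which is the non-lc locus.
\end{proof}

\section{Log Canonical Series}

\subsection{Truncations}

\begin{defn}
An \textbf{lc series} on a smooth $S$-variety $W$ is a sequence $\DD=(D_k)_{k\geq0}$ of $\RR$-divisors such that $D_k\geq0$ for $k\geq1$, $\sum\|[D_k]\|<\infty$, and $(W,D_0+\dots+D_N)$ is sub-lc for all $N$. For a quasi-monomial valuation $u$, put
$$A_\DD(u)=A_W(u)-\sum_{k\geq0}u(D_k)\geq0.$$
\end{defn}

We move $\DD$ to a higher smooth model by taking the crepant pullback of $D_0$ and the usual pullback of the other terms. This does not change $A_\DD$.

\begin{defn}
A \textbf{truncation} is a finitely supported sequence $c=(c_k)_{k\geq1}$ of nonnegative reals. Put $D_c=D_0+\sum c_kD_k$. A property holds \textbf{for fine $c$} if there are $\epsilon>0$ and an absolutely summable sequence $(\ell_k)$ in a finite dimensional real vector space such that it holds whenever
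$$c_k\leq1+\epsilon\ \text{ for all }k,\qquad \sum c_k\ell_k=\sum\ell_k.$$
\end{defn}

Such $c$ exist. Choose $\ell_1,\dots,\ell_K$ spanning the span of all $\ell_k$. For $N\gg0$, the tail $\sum_{k>N}\ell_k$ is a combination of them with arbitrarily small coefficients, and we add this combination to $\sum_{k\leq N}\ell_k$.

Finitely many properties that hold for fine $c$ hold simultaneously for fine $c$. Examples are $[D_c]=\sum[D_k]$, and $A_{W,D_c}(u)=A_\DD(u)$ for one given $u$.

\begin{thm}\label{trunc}
Let $\DD$ be an lc series on $W$, and let $W\to V$ be a birational morphism to a normal $S$-variety. Assume that
\begin{equation}\label{hyp}
K_W+\sum D_k\equiv_V0,\qquad A_\DD(Q)\leq1\ \text{ for all prime divisors }Q\subset V.
\end{equation}
Then $(W,D_c)$ is sub-lc for fine $c$.
\end{thm}

We keep these hypotheses until the proof is completed in Section 4. For fine $c$ the pushforward of $D_c$ to $V$ is effective. Indeed, only the finitely many components $Q$ of $D_0$ matter, and there the coefficient is $1-A_\DD(Q)$.

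\begin{lem}\label{summable}
There are $\epsilon_k\geq0$ with $\sum\epsilon_k<\infty$ such that $u(D_k)\leq\epsilon_kA_W(u)$ for all $k\geq1$ and all quasi-monomial $u$.
\end{lem}

\begin{proof}
Since $u(D)\leq A_W(u)\max_p\mult_pD$ for $D\geq0$, it suffices to show that the maximal multiplicities are summable. If $W$ lies over the closed point, use \eqref{degree}. Otherwise, as $A_W$ decreases on higher models, we may assume that the reduced closed fiber is an snc divisor $\sum G_i$. Write $D_k=\sum d_{ki}G_i+D_k'$, where $D'_k$ contains no $G_i$. Log canonicity gives $\sum_kd_{ki}<\infty$. So the classes of the $D_k'$ are absolutely summable, and \eqref{degree} applies to them. (If $\dim W=1$, then $D_k'=0$.)
\end{proof}

\subsection{Partial resolutions and lc places}

\begin{lem}\label{model}
After passing to a higher $W$, the map $W\to V$ factors through a $\QQ$-factorial klt $Y$ for which \eqref{hyp} also holds.
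\end{lem}

\begin{proof}
Take $Y$ and $E=\sum E_i$ as in Theorem \ref{known}(1), followed by a small $\QQ$-factorialization over $S$. For fine $c$, the pushforward of $D_c$ to $Y$ is $\Theta'+\sum(1-A_\DD(E_i))E_i$, where $\Theta'\geq0$ has no exceptional component. Thus $\Theta'$ is movable over $V$, and so is
$$\sum A_\DD(E_i)E_i\equiv_VK_Y+E+\Theta'.$$
Hence $A_\DD(E_i)=0$ for all $i$.
\end{proof}

Fix this $p:W\to Y$. Put $\Theta_k=p_*D_k$, $\Theta_c=p_*D_c$ and $u(\Theta)=\sum_{k\geq0}u(\Theta_k)$. For fine $c$, we have
\begin{equation}\label{crepant}
\Theta_c\geq0,\qquad K_W+D_c=p^*(K_Y+\Theta_c).
\end{equation}
The exceptional divisor $p^*\Theta_k-D_k$ depends linearly on $[D_k]$. Also $A_W\leq CA_Y$, because $Y$ is klt. After enlarging the summable sequence $(\epsilon_k)$, we get
\begin{equation}\label{tail}
0\leq u(\Theta_k)\leq\epsilon_kA_Y(u)\quad(k\geq1),\qquad A_\DD(u)=A_Y(u)-u(\Theta).
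\end{equation}
In particular, given $\delta>0$, for fine $c$ we have
\begin{equation}\label{near}
u(\Theta_c)\leq u(\Theta)+\delta A_Y(u)\quad\text{for all }u.
\end{equation}

\begin{lem}\label{places}
There are finitely many quasi-monomial valuations $v$ with $A_\DD(v)=0$ such that, for fine $c$, the pair $(Y,\Theta_c)$ is lc outside the closures of their centers.
\end{lem}

\begin{proof}
For $y\in Y$, let $\mu(y)\in[0,1]$ be the supremum of $0$ and the ratios $u(\Theta)/A_Y(u)$, over divisorial $u$ that are nonnegative on $\OO_{Y,y}$. The analogous function for a partial sum is computed on a log resolution, so it is upper semicontinuous. By \eqref{tail}, $\mu$ is a uniform limit of these functions. As $Y$ is noetherian, the closed set $\mathcal N=\{\mu=1\}$ equals $\{\mu\geq1-2t\}$ for some $0<t<1/2$. By \eqref{near}, $(Y,\Theta_c)$ is lc outside $\mathcal N$ for fine $c$.

Let $\eta$ be a generic point of $\mathcal N$. Take a partial sum $\Theta'=\sum_{k\leq N}\Theta_k$ with $\sum_{k>N}\epsilon_k\leq t$. Over the punctured spectrum of $\OO_{Y,\eta}$ we have $u(\Theta')\leq(1-2t)A_Y(u)$. A log resolution of $\Theta'$ and $\mm_\eta$ then gives a constant $C>0$ such that
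$$u(\Theta)\leq u(\Theta')+tA_Y(u)\leq(1-t)A_Y(u)+Cu(\mm_\eta)$$
for all divisorial $u$ that are nonnegative on $\OO_{Y,\eta}$.

Choose such valuations $u_i$ with $A_Y(u_i)=1$ and $u_i(\Theta)\to1$. For $0\neq g\in\OO_{Y,\eta}$ we have $u_i(g)\leq1/\lct(g)$. So the limit $w$ of the $u_i$ along a nonprincipal ultrafilter is a real valuation. It satisfies $w(\mm_\eta)\geq t/C$, and $w(\Theta)=1$ by dominated convergence.

The ideals $\fa_j=\{g: w(g)\geq j\}$ are $\mm_\eta$-primary, and $\lct(\fa_j)\leq\lim1/u_i(\fa_j)\leq1/j$. Theorem \ref{known}(5) gives a quasi-monomial $v$ centered at $\eta$ with $A_Y(v)\leq1$ and $v(\fa_\bullet)=1$. The last equality implies $v\geq w$ on $\OO_{Y,\eta}$. For fine $c$ the divisor $\Theta_c$ is effective, so
$$v(\Theta)=v(\Theta_c)\geq w(\Theta_c)=w(\Theta)=1.$$
Hence $A_\DD(v)=0$.
\end{proof}

\section{Adjunction for Series}

Fix a quasi-monomial $v=v_\alpha$ with $A_\DD(v)=0$. We take $W$ adapted to $v$, so that the $\Sigma_j$ together with the $p$-exceptional divisors are snc. Put $\psi(\beta)=A_\DD(v_\beta)$ for $\beta\in\RR^r_{>0}$.

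\begin{lem}\label{restrict}
The function $\psi$ is Lipschitz on a conical neighborhood of $\alpha$. The sum $\sum_{k\geq0}\vm(D_k)$ converges absolutely to $(1,\dots,1)$. The sequence $\DD_Z=((D_k)_Z)$ is an lc series on $Z$.
\end{lem}

\begin{proof}
For $k\geq1$, the function $\beta\mapsto v_\beta(D_k)$ is concave, homogeneous, and lies between $0$ and $C\epsilon_k\sum\beta_j$. So it is Lipschitz with constant $O(\epsilon_k)$ on a fixed conical neighborhood of $\alpha$. For every $k\geq0$ it is linear near $\alpha$, with gradient $\vm(D_k)$. By dominated convergence, $\psi$ is differentiable at $\alpha$ with gradient $(1,\dots,1)-\sum\vm(D_k)$. This gradient vanishes because $\alpha$ is a minimum. The classes $[(D_k)_Z]$ are absolutely summable, since the $[D_k]$ and the $\vm(D_k)$ are.

Let $Q$ be a prime divisor over $Z$ with center $z$. Identify $\widehat\OO_{W,z}$ with $\widehat\OO_{Z,z}[[x_1,\dots,x_r]]$. For $t>0$, the formula
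$$w_t\Bigl(\sum g_bx^b\Bigr)=\min_b\bigl(\langle b,\alpha\rangle+t\ord_Q(g_b)\bigr)$$
defines a quasi-monomial valuation with log discrepancy $A_W(v)+tA_Z(Q)$. We have $w_t(D_k)\geq v(D_k)$ for all $k\geq1$. For fixed $N$ and small $t$, we have $w_t(D_k)=v(D_k)+t\ord_Q((D_k)_Z)$ for $k\leq N$. All partial sums stay sub-lc after completion, so
$$0\leq A_\DD(w_t)-A_\DD(v)\leq t\Bigl(A_Z(Q)-\sum_{k\leq N}\ord_Q((D_k)_Z)\Bigr).$$
Thus every partial sum of $\DD_Z$ is sub-lc.
\end{proof}

To use induction we need a model of $Z$ on which $\DD_Z$ is effective. We find it inside a partial resolution of $Y$. Fix $\epsilon_0\leq1/r$ as in Theorem \ref{known}(2).

\begin{lem}\label{extract}
There are a $\QQ$-factorial klt model $Y'\to Y$ and prime divisors $F_1,\dots,F_r$ on $Y'$, including all exceptional ones, such that
\begin{enumerate}
\item $A_\DD(F_j)<\epsilon_0$, and $(Y',\sum F_j)$ is lc;
\item the center $\zeta$ of $v$ on $Y'$ has codimension $r$ and residue field $\CC(Z)$, and the numbers $v(F_j)$ are positive and $\QQ$-linearly independent.
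\end{enumerate}
\end{lem}

\begin{proof}
By Kronecker's theorem, the lattice points with large first coordinate have dense image in $\RR^r/\RR\alpha$. Choose $r$ of them whose images are the vertices of a small simplex around $0$, and rescale them to primitive vectors $\beta_1,\dots,\beta_r\in\ZZ^r_{>0}$. They span a cone with $\alpha$ in its interior, and they lie as close as we like to the ray $\RR_{>0}\alpha$. Let $\ord_{F_j}=v_{\beta_j}$. Since $\psi$ is Lipschitz and vanishes on this ray, we can arrange $A_\DD(F_j)<\epsilon_0$.

Take a toroidal blowup $W_1\to W$ having this cone in its fan, and let $\zeta$ be the center of $v$ on $W_1$. The ring $\OO_{W_1,\zeta}$ is $\QQ$-factorial. Property (2) holds on $W_1$, since $\alpha=\sum v(F_j)\beta_j$. Every divisor through $\zeta$ that is exceptional over $Y$ is one of the $F_j$.

For small $\delta>0$ and fine $c$, put $\Delta^\circ=(1-\delta)\Theta_c\geq0$. Then $(Y,\Delta^\circ)$ is klt by \eqref{near}, and $A_{Y,\Delta^\circ}(F_j)<\epsilon_0$. By \cite[Corollary 1.4.3]{BCHM}, there is a $\QQ$-factorial $Y''\to Y$ extracting exactly the exceptional $F_j$. It is of Fano type over $Y$. Let $H$ be ample on $W_1$, and let $H''$ be its transform on $Y''$. By \cite{BCHM}, $H''$ has an ample model $Y^a$ over $Y$.

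Locally over $Y$, the sections of $mH''$ include those of $mH$. They are also regular at $\zeta$ as sections of $mH$, because every divisor through $\zeta$ appears on $Y''$. Hence $W_1\dashrightarrow Y^a$ is an isomorphism at $\zeta$, and all $F_j$ appear on $Y^a$. The crepant pullback of $\Delta^\circ$ to $Y^a$ is klt and is at least $(1-\epsilon_0)\sum F_j$. Let $Y'$ be a small $\QQ$-factorialization of $Y^a$. It is an isomorphism over $\zeta$, and $(Y',\sum F_j)$ is lc by the choice of $\epsilon_0$.
\end{proof}

\begin{prop}\label{effective}
Let $Z'$ be the normalization of the closure of $\zeta$ in $Y'$. Then $A_{\DD_Z}(Q)\leq1$ for every prime divisor $Q\subset Z'$.
\end{prop}

\begin{proof}
\emph{Step 1.} Fix $Q$. For fine $c$, in addition to \eqref{crepant}, the divisor $D_c$ is balanced, $A_{Y,\Theta_c}(F_j)<\epsilon_0$, and $A_{Z,(D_c)_Z}(Q)=A_{\DD_Z}(Q)$. By taking convex combinations, it suffices to treat an effective $\QQ$-divisor $\Delta$ on $Y$ with
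$$A_{Y,\Delta}(v)=0,\qquad A_{Y,\Delta}(F_j)<\epsilon_0.$$
Let $q\in Y'$ be the image of the generic point of $Q$. It has codimension $r+1$. Let $\omega$ generate $\OO(l(K_Y+\Delta))$ at the image of $q$ in $Y$. We must show that
$$a(Q):=1+\tfrac1l\ord_Q(\Res_v\omega)\leq1.$$

\emph{Step 2.} Pass to the strict henselization of $\OO_{Y',q}$, and then take index one covers of the $F_j$ in turn. We obtain a normal local ring $\OO$, \'etale over $Y'$ in codimension one, in which $F_j$ pulls back to a principal divisor $\ddiv x_j$. The ring $\OO$ is klt, hence Cohen--Macaulay, and $(\Spec\OO,\sum\ddiv x_j)$ is lc.

Apply adjunction to these Cartier divisors one at a time \cite[Section 2.1]{Kol}. It shows that the $x_j$ form a regular sequence and that the curve $\Gamma=V(x_1,\dots,x_r)$ is semi-log canonical. So $\Gamma$ is regular or has a node. With $\kappa$ the residue field, the deformation theory of a node gives
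$$\widehat\OO=\kappa[[x,s]]\quad\text{or}\quad\widehat\OO=\kappa[[x,s,s']]/(ss'-h(x)),\quad h(0)=0.$$

The composite of $v$ and $\ord_Q$ dominates $\OO_{Y',q}$. Extend it to a valuation dominating $\OO$. The resulting extension $\tilde v$ of $v$ is centered at the generic point of a branch $\Gamma_1$ of $\Gamma$, and we may take $s$ as the parameter on $\Gamma_1$. At that generic point the $x_j$ are regular parameters with independent values, so $\tilde v$ is monomial in them. The closed point $\tilde Q$ of $\Gamma_1$ lies over $Q$ with some ramification index $e\geq1$. Since residues commute with algebraic extensions, $a(\tilde Q)=e\,a(Q)$. So it is enough to prove $a(\tilde Q)\leq1$.

\emph{Step 3.} Let $\omega_0$ generate the invertible sheaf $\OO(K+\sum\ddiv x_j)$ on $\Spec\OO$. Its residue generates the dualizing sheaf of $\Gamma$. Hence the residue has order $0$ at $\tilde Q$ in the regular case and order $-1$ in the nodal case.

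Put $b_j=lA_{Y,\Delta}(F_j)$. Since $\Delta\geq0$ and $Y'$ has no exceptional divisors other than the $F_j$, we have
$$\omega=x^bg^{-1}\omega_0^{\otimes l},\qquad g\in\OO.$$
Both $\omega$ and $\omega_0$ have log discrepancy $0$ at $\tilde v$, so $\tilde v(g)=\tilde v(x^b)$. Expand $g$ in $\kappa((s))[[x]]$, substituting $s'=h(x)/s$ in the nodal case. The residue of $g/x^b$ is the coefficient $g_b$ of $x^b$.

In the regular case $g_b\in\kappa[[s]]$, so $a(\tilde Q)=1-\frac1l\ord_s g_b\leq1$. In the nodal case each factor $1/s$ comes with a factor $h(x)\in(x)$. So $g_b$ has a pole of order at most $\sum b_j$, and
$$a(\tilde Q)=-\tfrac1l\ord_sg_b\leq\tfrac1l\sum b_j<r\epsilon_0\leq1.$$
This proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{trunc}]
We use induction on $\dim W$, the case of dimension $0$ being trivial. Let $v$ be one of the valuations in Lemma \ref{places}. By Lemma \ref{restrict}, $\DD_Z$ is an lc series, and
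$$K_Z+\sum(D_k)_Z\equiv\Bigl(K_W+\sum D_k\Bigr)\Big|_Z\equiv_Y0.$$
Move $\DD_Z$ to a smooth model dominating $Z$ and $Z'$. By Proposition \ref{effective}, it satisfies \eqref{hyp} over $Z'$. By induction, $(Z,(D_c)_Z)$ is sub-lc for fine $c$. Also $D_c$ is balanced for fine $c$. By \eqref{crepant} and Lemma \ref{inversion}, $(Y,\Theta_c)$ is lc near the closure of the center of $v$.

There are finitely many such $v$. So $(Y,\Theta_c)$ is lc everywhere for fine $c$, and $(W,D_c)$ is sub-lc.
\end{proof}

\begin{cor}\label{boundary}
In Theorem \ref{trunc}, there is an effective $\QQ$-divisor $\Delta$ on $V$, supported on the pushforwards of finitely many $D_k$, such that $K_V+\Delta$ is $\QQ$-Cartier and $(V,\Delta)$ is lc.
\end{cor}

\begin{proof}
For fine $c$, the pair $(Y,\Theta_c)$ is lc, $\Theta_c\geq0$, and $K_Y+\Theta_c\equiv_V0$. The divisors with these properties that are supported on $\Theta_c$ form a rational polytope. Choose a rational point of it, apply Theorem \ref{known}(3), and push forward to $V$.
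\end{proof}

\section{Finite Endomorphisms}

Let $\phi$ be a finite endomorphism of $T=\Spec R$ of degree $d$. We may assume $\dim T\geq2$, and we use the notation of Section \ref{weil}. When $R$ is complete, differentials are continuous.

\begin{lem}\label{locus}
If $\phi$ is contracting, then $\fs=0$. If $d\geq2$, then $V(\fs)$ contains a nonclosed point.
\end{lem}

\begin{proof}
In the first case $v_0(\mm_k)\to\infty$. In the second, the multiplicities $e(\mm_k)=d^ke(\mm)$ are unbounded, so $\fs$ is not $\mm$-primary.
\end{proof}

From now on, $T$ is $\QQ$-Gorenstein and lc at a point $\xi\in V(\fs)$. Fix a nonzero rational top form $\omega$ on $X$, and let $K=\ddiv\omega$. Put $A_\omega(\ord_E)=1+\ord_E\omega$, extended by homogeneity. Then $A_{\phi^*\omega}(w)=A_\omega(\phi_*w)$. For a $\QQ$-divisor $B$, the function
$$A_B(v)=A_\omega(v)-v(K+B)$$
does not depend on $\omega$. Let $P=\frac1d\phi_*$, acting on Weil divisors.

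\begin{prop}\label{decay}
We have $A_0\geq0$, and $[P^kK]\to0$ in $\Cl(T)$.
\end{prop}

\begin{proof}
\emph{Step 1.} Choose $h\in\OO_T(-lK)$ and $h'\in\OO_T(lK)$ that are generators at $\xi$. The pair $(T,\frac1l\ddiv h-K)$ is lc at $\xi$. Multiply $hh'$ by a high power of an element of $R\setminus\xi$ vanishing on the non-lc locus of this pair. Checking on a log resolution, we obtain $g\in R\setminus\xi$ with
$$\delta_K(w)\leq w(g),\qquad -A_0(w)\leq w(g)\qquad\text{for all }w.$$
No power of $g$ lies in $\fs$, and the ideals $\mm_k$ decrease. By the valuative criterion for integral closure, there is no $\lambda>0$ such that
\begin{equation}\label{impossible}
w(g)\geq\lambda\,w(\mm_k)\quad\text{for all }w
\end{equation}
holds for infinitely many $k$.

\emph{Step 2.} Since $\ddiv\phi^*\omega\geq\phi^*K$, Lemma \ref{pullback}(3) gives $A_0(w)\leq A_0(\phi_*w)$. Suppose $A_0(v)=-a<0$. Then $w(g)\geq a$ whenever $\phi^k_*w=v$. So the coefficients $\sigma_i\in R$ of the characteristic polynomial of $g$ with respect to $\phi^k$ satisfy $v(\sigma_i)\geq ia$. By \eqref{izumi}, $\ord_\mm\sigma_i\geq ia/C_v$. For every $w$ we get
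$$w(g)\geq\min_i\tfrac1i\,w\bigl((\phi^k)^*\sigma_i\bigr)\geq(a/C_v)\,w(\mm_k).$$
This is \eqref{impossible} for all $k$, a contradiction.

\emph{Step 3.} By Lemma \ref{pullback}, the conditions $[D]=0$, $\delta_D=0$ and $\delta_D(v_0)=0$ are equivalent, and $\phi^*$ preserves them. Taking norms of sections and using \eqref{izumi} gives $\delta_{\phi_*D}(v_0)\leq C\delta_D(v_0)$. So both $\phi^*$ and $P$ act on $\Cl(T)$. As $P\phi^*=1$ and the space is finite dimensional, $\phi^*P=1$ there.

For $f\in R$ we have $(\phi_*^kw)(f)\geq w(\mm_k)\ord_\mm f\geq w(\mm_k)v_0(f)/C_{v_0}$. Therefore
$$w(g)\geq\delta_K(w)=\delta_{P^kK}(\phi^k_*w)\geq w(\mm_k)\,\delta_{P^kK}(v_0)/C_{v_0}.$$
Step 1 forces $\delta_{P^kK}(v_0)\to0$, and Lemma \ref{pullback}(2) finishes the proof.
\end{proof}

\begin{prop}\label{series}
For $k\geq1$, let $D_k$ be the strict transform on $W$ of $P^k\Ram(\phi)$. There is a $\pi$-exceptional $\RR$-divisor $D_0$ such that $\sum\|[D_k]\|<\infty$, $K_W+\sum_{k\geq0}D_k\equiv0$, and $(W,D_0+\dots+D_N)$ is sub-lc for all $N$.
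\end{prop}

\begin{proof}
Put $B_k=P^k\Ram(\phi^k)=\sum_{j=1}^kP^j\Ram(\phi)$ and $\omega_k=(\phi^k)^*\omega$. Then $P^k\ddiv\omega_k=K+B_k$, so $K+B_k\sim_\QQ P^kK$.

If $f\in\OO_T(-m\ddiv\omega_k)$, its norm under $\phi^k$ lies in $\OO_T(-md^k(K+B_k))$. For given $v$ we have $v(\Nm f)=\sum n_ww(f)$, where $w$ runs over the valuations with $\phi_*^kw=v$, $n_w>0$ and $\sum n_w=d^k$. Thus
$$A_{B_k}(v)\geq d^{-k}\sum n_w\bigl(A_{\omega_k}(w)-\tfrac1mw(f)\bigr).$$
For general $f$ and $m\to\infty$, the right side tends to $d^{-k}\sum n_wA_0(w)\geq0$. Hence $A_{B_k}\geq0$.

Write
$$\pi^*(K+B_k)=K_W+E^{(k)}+D_1+\dots+D_k$$
with $E^{(k)}$ exceptional. The definitions give $v(\pi^*D)\leq v(D)$ for every $D$. So $(W,E^{(k)}+D_1+\dots+D_k)$ is sub-lc. The coefficients of $E^{(k)}$ are nondecreasing in $k$ and at most $1$. Let $D_0=\lim E^{(k)}$. Letting $k\to\infty$ with $N$ fixed shows that $(W,D_0+\dots+D_N)$ is sub-lc.

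Choose divisors $M_j$ giving a basis of $\Cl(T)$. By Proposition \ref{decay}, $[K+B_k]=\sum_jt_{jk}[M_j]$ with $t_{jk}\to0$. By Lemma \ref{pullback}(1) and subadditivity,
$$[\pi^*(K+B_k)]=\Bigl[\pi^*\sum_jt_{jk}M_j\Bigr]\longrightarrow0\quad\text{in }N^1(W).$$
Hence $K_W+\sum D_k\equiv0$. In particular $\sum\deg D_k$ converges, and \eqref{degree} gives absolute convergence of the classes.
\end{proof}

\begin{proof}[Proof of Theorems \ref{isolated}, \ref{contracting} and \ref{main}]
Lemma \ref{locus} gives the last two assertions of Theorem \ref{main}. So it remains to prove (1)--(3).

\emph{Step 1.} Suppose $\phi$ is algebraic. Then $T=S$, and Proposition \ref{series} gives an lc series satisfying \eqref{hyp} with $V=S$. Corollary \ref{boundary} gives an lc boundary on $S$ with the support stated in (2).

\emph{Step 2.} Suppose $\phi$ is formal and the singularity is isolated. Choose $W$ to be the base change of a log resolution $W^h\to S$ that blows up an ideal primary to the maximal ideal. Its pullback $\mathcal I$ is ample, so $H^1(\mathcal I^j/\mathcal I^{j+1})=0$ for $j\gg0$. Hence a line bundle on $W$ is determined by its restriction to a high thickening of the closed fiber. By Artin approximation \cite[Theorem 3.5]{Art}, that restriction comes from a line bundle on $W^h$. So every line bundle on $W$ comes from $W^h$.

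Let $m_kD_k$ be integral, and let $\mathcal L_k$ on $W^h$ pull back to $\OO(m_kD_k)$. By flat base change, the base ideal $\mathfrak b_k$ of $\mathcal L_k$ pulls back to an ideal containing $\OO(-m_kD_k)$. The divisor $D_0$ lies in the closed fiber, so it is defined on $W^h$. Thus $(W^h,D_0,\prod_{k\leq N}\mathfrak b_k^{1/m_k})$ is sub-lc for all $N$.

Choose finite dimensional $\CC$-spaces $U_k$ generating $H^0(\mathcal L_k)$. For each $N$, Bertini's theorem shows that $(W^h,D_0+\sum_{k\leq N}\frac1{m_k}\ddiv s_k)$ is sub-lc for general $(s_k)\in U_1\times\dots\times U_N$. These countably many open conditions are defined over a countable subfield of $\CC$. We meet them all by giving the $s_k$ coordinates that are algebraically independent over this subfield. Replacing $D_k$ by $\frac1{m_k}\ddiv s_k$, we obtain an lc series on $W^h$ satisfying \eqref{hyp} over $S$. Corollary \ref{boundary} again gives an lc boundary on $S$.

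If $\Ram(\phi)=0$, then $D_k=0$ for $k\geq1$, and no replacement is needed. The boundary is then zero in both steps, which proves (3).

\emph{Step 3.} Write the lc boundary on $S$ as $\frac1m\ddiv f-K$, with $f\in\OO_X(-mK)\otimes\OO^h_{X,0}$. Then $A_\omega(v)\geq\frac1mv(\OO_X(-mK))$ for all divisorial valuations over $S$, and hence for all those over $\Spec\OO_{X,0}$. By Bertini's theorem, a general combination $f'$ of local generators of $\OO_X(-mK)$ gives an lc boundary $\frac1m\ddiv f'-K$ on a Zariski neighborhood of $0$. This proves (1).
\end{proof}

\end{document}
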